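\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
\newcommand{\sW}{\mathscr W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\km}{\mathfrak m}
\newcommand{\kp}{\mathfrak p}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
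\newcommand{\dF}{\mathrm{D}F}

\title[Nonsingular forms over Laurent series fields]{Nonsingular forms over Laurent series fields in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $k$ is a $C_i$ field, of any characteristic, every nonsingular form of degree $d$ in more than $d^{i+2}$ variables over $k((x,y))$ has a nontrivial zero. In particular, $d^3+1$ variables suffice over $\bF_q((x,y))$, for all $d$ and all $q$. The result extends to the fraction fields of two-dimensional excellent henselian local domains of equal characteristic. It rests on a version of Hensel's lemma in dimension~$2$ in which the required precision does not depend on the approximate solution.
\end{abstract}

\maketitle

\section{Introduction}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. Algebraically closed fields are $C_0$ and finite fields are $C_1$. If $k$ is $C_i$, an extension of $k$ of transcendence degree $n$ is $C_{i+n}$, by the theorem of Tsen, Lang \cite{Lang} and Nagata \cite{Nagata}, and the field $k((x))$ is $C_{i+1}$, by a theorem of Greenberg \cite{Greenberg}.

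Much less is known about the fraction field $k((x,y))$ of $k[[x,y]]$. It has infinite transcendence degree over $k((x))$ and it is not complete for any discrete valuation, so that neither theorem applies. The following question has long been open, even when $k$ is algebraically closed (see \cite{CTOP}).

\begin{question}
\label{q:main}
If $k$ is a $C_i$ field, is $k((x,y))$ a $C_{i+2}$ field?
\end{question}

The evidence concerns forms that can be diagonalized. Choi, Dai, Lam and Reznick \cite{CDLR} handled diagonal forms over $k((x,y))$, for $k$ algebraically closed, by using the Weierstrass preparation theorem to make their coefficients polynomial in~$y$. Over fraction fields of two-dimensional excellent henselian local domains of residue characteristic $\neq 2$, the expected bound for quadratic forms is due to Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{CTOP} when the residue field is algebraically closed, and to Hu \cite{Hu} when it is finite. Forms of degree $\geq 3$ have moduli, and in general no change of variables makes their coefficients algebraic over $k((x))(y)$.

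In this article, we establish the bound predicted by Question~\ref{q:main} for all nonsingular forms.

\begin{thmintro}[Theorem~\ref{th:main}]
\label{intro:A}
Let $K$ be the fraction field of a two-dimensional excellent henselian local domain that contains a field and whose residue field is $C_i$. Every nonsingular form of degree $d$ in more than $d^{i+2}$ variables over $K$ has a nontrivial zero.
\end{thmintro}

No assumption is made on the characteristic, which may be smaller than $d$ or divide it, nor on the size or the perfectness of the residue field. For instance, a nonsingular cubic form in $28$ variables over $\bF_2((x,y))$ or over $\bF_3((x,y))$ has a nontrivial zero. The bound is optimal for $k((x,y))$ when $k$ is finite or algebraically closed (Remarks~\ref{rmks:final}~(i)).

Theorem~\ref{intro:A} extends at once to forms whose singular locus has codimension $>d^{i+2}$ (Corollary~\ref{cor:birch}). We do not treat forms with a larger singular locus. For this reason, Theorem~\ref{intro:A} falls short of a complete answer to Question~\ref{q:main}.

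To explain the proof, let $F$ be a form over $R=k[[x,y]]$. By Weierstrass division, one can approximate $F$ by forms defined over the $C_{i+2}$ field $k((x))(y)$, and these have zeros. One would like to correct such a zero $s$ into a zero of~$F$. Newton's method requires the error to be small compared with the derivatives of $F$ at $s$. However, the coordinates of $s$ vanish at the origin to an order over which one has no control, and improving the approximation changes~$s$. The next theorem breaks this circle.

\begin{thmintro}[Theorem~\ref{th:hensel}]
\label{intro:B}
Let $R$ be a two-dimensional complete normal noetherian local domain, with fraction field $K$. Let $F$ be a form of degree $d\geq 2$ in $N>d^2$ variables over $R$ that is nonsingular over $K$. There exists a nonzero $\theta\in R$ with the following property: if some nonzero $s=(s_1,\dots,s_N)\in R^N$ satisfies
\[
F(s)\in\theta\cdot(s_1R+\dots+s_NR)^d,
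\]
then $F$ has a nontrivial zero over $K$.
\end{thmintro}

The point is that $\theta$ does not depend on $s$. The vector $s$ defines a morphism to $\bP^{N-1}$ on some blow-up $S$ of $\Spec(R)$, and the obstruction to correcting it lies in the first cohomology group of a vector bundle on $S$. We kill this group by allowing poles along an ample divisor. Each pole is then filled in with a very free rational curve on the hypersurface $F=0$.

Attaching rational curves in order to remove obstructions is the idea behind the comb smoothing technique of Koll\'ar, Miyaoka and Mori \cite{KMM}, as used in \cite{GHS} and \cite{HT}. It has analytic counterparts in the work of Gournay \cite{Gournay} and of Du, Guo and Xie \cite{DGX}. Here, the curves must be defined over valuation rings with arbitrary residue fields, and their degeneracy must be bounded independently of~$s$. We obtain such curves in Proposition~\ref{prop:teeth}, by applying Koll\'ar's theorem on rational curves over large fields \cite{Kollocal,Kolfertile} to an ultraproduct. The use of ultraproducts to produce uniform bounds in approximation theorems goes back to \cite{BDLD}.

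For this to work, the hypersurface must contain very free curves over an algebraically closed field. Smooth Fano hypersurfaces do in characteristic $0$ (see \cite[V.2.13]{Kollarbook}), and so do those of index $\geq 2$ in characteristic $p>d$, by a theorem of Starr, Tian and Zong \cite{STZ}. To cover the remaining characteristics, we prove:

\begin{thmintro}[Theorem~\ref{th:free}]
\label{intro:C}
Over an algebraically closed field of any characteristic, every smooth hypersurface of degree $d$ in $\bP^{N-1}$ with $N>d^2$ and $d\geq 2$ contains a very free rational curve.
\end{thmintro}

As in the work of Browning and Sawin \cite{BS}, we detect the failure of freeness by a linear form on a space of polynomials. Instead of estimating exponential sums, we bound the number of curves obstructed by a given linear form by degenerating them to curves of lower degree.

Theorem~\ref{intro:C} is proved in Section~\ref{sec:free}, and its uniform version over valuation rings in Section~\ref{sec:val}. Section~\ref{sec:hensel} is devoted to Theorem~\ref{intro:B}, from which we deduce Theorem~\ref{intro:A} in Section~\ref{sec:fields}.

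\subsection{Notation and conventions}

Throughout, $F$ is a form of degree $d\geq 2$ in $N$ variables $T_1,\dots,T_N$ (Theorem~\ref{intro:A} is trivial for $d=1$). If $u$ and $v$ are vectors, we set $\dF_u(v)=\sum_j\partial_jF(u)\,v_j$. We say that $F$ is \emph{nonsingular} over a field if $F$ and the $\partial_jF$ have no common nontrivial zero over its algebraic closure.

A vector with entries in a local ring is \emph{primitive} if one of its entries is a unit. If $A$ is a ring, $A[t]_m$ denotes the module of polynomials of degree $\leq m$. We identify it with $H^0(\bP^1_A,\sO(m))$. A morphism $g:\bP^1\to X$ to a smooth variety is \emph{very free} if $g^*T_X$ is ample. A field is \emph{large} if every smooth curve over it that has a rational point has infinitely many.

\section{Very free curves on hypersurfaces}
\label{sec:free}

The goal of this section is the following theorem.

\begin{thm}
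\label{th:free}
Let $F$ be a nonsingular form over an algebraically closed field $\kappa$. If $N>d^2$, the hypersurface $X\subset\bP^{N-1}_\kappa$ defined by $F$ contains a very free rational curve.
\end{thm}

\subsection{Polynomial solutions}

For $M\geq 0$, consider the affine cone
\[
Z_M=\{\gamma\in\kappa[t]_M^N\mid F(\gamma)=0\}.
\]
It is cut out by $dM+1$ equations in $N(M+1)$ variables, so that
\begin{equation}
\label{eq:lower}
\dim Z_M\geq (N-d)M.
\end{equation}
Let $Z_M^\circ\subset Z_M$ be the open subset of those $\gamma$ whose entries, viewed as sections of $\sO(M)$, have no common zero in $\bP^1$. Such a $\gamma$ defines a morphism $g:\bP^1\to X$. As $X$ is smooth, there are exact sequences of vector bundles
\begin{gather}
\label{eq:kernel}
0\to\sK_\gamma\to\sO(M)^N\xrightarrow{\ \dF_\gamma\ }\sO(dM)\to 0,\\
\label{eq:euler}
0\to\sO\xrightarrow{\ \gamma\ }\sK_\gamma\to g^*T_X\to 0.
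\end{gather}
These sequences exist over any field over which $F$ is nonsingular.

\subsection{Obstructions}

Fix $M\geq 3$ and set $m=(d-1)M$. An \emph{obstruction} for $\gamma\in Z_M^\circ$ is a nonzero linear form $\alpha$ on $\kappa[t]_{dM-2}$, considered up to a scalar, that vanishes on $\dF_\gamma(\kappa[t]_{M-2}^N)$. If $\gamma$ has no obstruction, then $H^1(\bP^1,\sK_\gamma(-2))=0$ by~\eqref{eq:kernel}. In this case $\sK_\gamma$ is ample, and $g$ is very free by~\eqref{eq:euler}.

With a linear form $\alpha$ on $\kappa[t]_{dM-2}$, we associate the subspace
\[
U(\alpha)=\{h\in\kappa[t]_m\mid\alpha(h\cdot\kappa[t]_{M-2})=0\}
\]
and the set $O(\alpha)\subset\{0,\dots,m\}$ of the orders at $t=0$ of its nonzero elements. Thus $O(\alpha)$ has cardinality $\dim U(\alpha)$. A nonzero $\alpha$ is an obstruction for $\gamma\in Z_M^\circ$ if and only if $\gamma$ belongs to the closed cone
\[
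B(\alpha)=\{\gamma\in Z_M\mid\partial_jF(\gamma)\in U(\alpha)\text{ for all }j\}.
\]

\begin{lem}
\label{lem:growth}
Let $U\subset\kappa[t]$ be a subspace of dimension $c\geq 1$. Then $\dim(U+tU)\geq c+1$. If equality holds, then $U=w\cdot\kappa[t]_{c-1}$ for some $w\in\kappa[t]$.
\end{lem}

\begin{proof}
The inequality is seen by considering degrees. For the second assertion, we argue by induction and may assume that $c\geq 2$. The space $U_1=\{h\in U\mid th\in U\}$ is isomorphic to $U\cap tU$, hence has dimension $c-1$. As $U_1+tU_1\subset U$, the first assertion gives $U_1+tU_1=U$, and we apply the induction hypothesis to $U_1$.
\end{proof}

\begin{lem}
\label{lem:obs}
Let $\alpha$ be an obstruction for some $\gamma\in Z_M^\circ$.
\begin{enumerate}[(i)]
\item The set $O(\alpha)$ has $(d-2)M+2$ elements, and is a union of at most two intervals of integers.
\item Let $c=0$ if $O(\alpha)$ is an interval, and let $c$ be the cardinality of its upper interval otherwise. The obstructions $\alpha'$ with $O(\alpha')=O(\alpha)$ lie in a variety of dimension $\leq dM-c$.
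\end{enumerate}
\end{lem}

\begin{proof}
We first claim that no nonzero $h\in\kappa[t]_{M-2}$ satisfies $\alpha(h\cdot\kappa[t]_m)=0$. Let $Y\subset\bP^1$ be the divisor of $h$, viewed as a section of $\sO(M-2)$. The kernel of the restriction map $\kappa[t]_{dM-2}\to H^0(Y,\sO(dM-2))$ is $h\cdot\kappa[t]_m$. The composition
\[
\kappa[t]_{M-2}^N\to H^0(Y,\sO(M-2))^N\xrightarrow{\ \dF_\gamma\ }H^0(Y,\sO(dM-2))
\]
is onto, since $H^1(\bP^1,\sO)=0$ and $Y$ is affine. Hence $\kappa[t]_{dM-2}$ is the sum of $h\cdot\kappa[t]_m$ and of $\dF_\gamma(\kappa[t]_{M-2}^N)$. As $\alpha\neq 0$, the claim follows.

The claim shows that $U=U(\alpha)$ has codimension $M-1$ in $\kappa[t]_m$, hence dimension $(d-2)M+2$. It also shows that
\[
U^+=\{h\in\kappa[t]_{m+1}\mid\alpha(h\cdot\kappa[t]_{M-3})=0\}
\]
has codimension $M-2$ in $\kappa[t]_{m+1}$, hence dimension $\dim U+2$. Since $U+tU\subset U^+$, the set $O(\alpha)\cup(O(\alpha)+1)$ has at most two more elements than $O(\alpha)$. This proves~(i).

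Assertion (ii) is clear if $c=0$. Assume that $c>0$ and let $\{a,\dots,a+c-1\}$ be the upper interval. The orders of the nonzero elements of $U+tU$ are now exactly the elements of $O(\alpha)\cup(O(\alpha)+1)$. Those that are $\geq a$ are $a,\dots,a+c$. Therefore $U'=U\cap t^a\kappa[t]$ has dimension $c$ and $U'+tU'$ has dimension $\leq c+1$. By Lemma~\ref{lem:growth}, we have $U'=w\cdot\kappa[t]_{c-1}$ for some nonzero $w\in t^a\kappa[t]_b$, where $b=m-a-c+1$.

The complement of $O(\alpha)$ in $\{0,\dots,m\}$ has $M-1$ elements. It contains $a-1$ and the $b$ integers $a+c,\dots,m$, so that $b\leq M-2$. Now $\alpha$ vanishes on $w\cdot\kappa[t]_{c+M-3}$, a space of dimension $c+M-2$, and $w$ varies, up to a scalar, in a projective space of dimension~$b$. The same holds for every $\alpha'$ as in (ii). These therefore lie in a variety of dimension at most $(dM-2)-(c+M-2)+b\leq dM-c$.
\end{proof}

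\subsection{Degenerating the obstructed curves}

\begin{lem}
\label{lem:fibre}
In the situation of Lemma~\ref{lem:obs}, there exists an integer $n$ such that $0\leq(d-1)n\leq(d-2)M+2-c$ and
\[
\dim B(\alpha)\leq (N-1)\Big(\frac{c}{d-1}+1\Big)+\dim Z_n.
\]
\end{lem}

\begin{proof}
Write $O(\alpha)=I\sqcup I'$, where $I$ is the lower interval and $I'$ has cardinality $c$. The substitutions $t\mapsto\varepsilon t$, for $\varepsilon\in\kappa^*$, preserve $Z_M$. As $\varepsilon$ tends to $0$, the image of $U(\alpha)$ tends, in the Grassmannian, to the space $U_0$ spanned by the $t^l$ with $l\in O(\alpha)$. Set
\[
B_0=\{\gamma\in Z_M\mid\partial_jF(\gamma)\in U_0\text{ for all }j\}.
\]
Semicontinuity of the dimension of the fibres, applied to the projectivized cones, gives $\dim B(\alpha)\leq\dim B_0$.

Let $\gamma\in B_0$ be nonzero, of degree $l$. Its leading coefficient is a nontrivial zero of $F$, at which some $\partial_jF$ does not vanish. Hence $(d-1)l\in O(\alpha)$. For the same reason, $(d-1)l\in O(\alpha)$ if $l$ is the order of $\gamma$ at $t=0$.

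Consider the cones $B_{0,l}=B_0\cap\kappa[t]_l^N$. If $(d-1)l\notin O(\alpha)$, then $B_{0,l}=B_{0,l-1}$. In any case, the coefficient of $t^l$ defines a morphism from $B_{0,l}$ to the affine hypersurface $F=0$, whose fibre above $0$ is $B_{0,l-1}$. Every irreducible component of $B_{0,l}$ contains $0$, so that $\dim B_{0,l}\leq\dim B_{0,l-1}+N-1$. At most $c/(d-1)+1$ integers $l$ satisfy $(d-1)l\in I'$.

It remains to bound the dimension of the cone of those $\gamma\in B_0$ that are zero or whose degree $l$ satisfies $(d-1)l\in I$. The order of such a $\gamma$ satisfies the same condition. This cone is therefore contained in $t^{l_0}Z_n$ for some $l_0\geq 0$ and some $n\geq 0$ with $(d-1)n\leq|I|=(d-2)M+2-c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
Let $\sigma=\limsup_n(\dim Z_n)/n$. By~\eqref{eq:lower}, we have
\begin{equation}
\label{eq:sigma}
N\geq\sigma\geq N-d>d(d-1)\geq 2.
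\end{equation}
Fix $0<\varepsilon<1$, and a constant $C$ such that $\dim Z_n\leq(\sigma+\varepsilon)n+C$ for all $n$.

There are arbitrarily large $n$ with $\dim Z_n\geq(\sigma-\varepsilon)n$. Every nonzero element of $Z_n$ is the product of an element of $Z_M^\circ$ and of an element of $\kappa[t]_{n-M}$, for some $M\leq n$. For such an $n$, we thus find $M\leq n$ with
\[
\dim Z_M^\circ\geq(\sigma-\varepsilon)n-(n-M)\geq(\sigma-\varepsilon)M.
\]
As $N(M+1)\geq(\sigma-\varepsilon-1)n$, the integers $M$ so obtained are unbounded.

Assume that $X$ contains no very free curve. Then every $\gamma\in Z_M^\circ$ has an obstruction~$\alpha$. Partition the variety of the pairs $(\gamma,\alpha)$ into finitely many constructible subsets, according to $O(\alpha)$. One of them has dimension $\geq(\sigma-\varepsilon)M$. Projecting it to the space of the $\alpha$ and applying Lemma~\ref{lem:obs}~(ii) and Lemma~\ref{lem:fibre}, we obtain, for some $c\geq 0$,
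\[
(\sigma-\varepsilon)M\leq dM-c+(N-1)\Big(\frac{c}{d-1}+1\Big)+(\sigma+\varepsilon)\frac{(d-2)M+2-c}{d-1}+C.
\]
Since $N-1-\sigma\leq d-1$, the coefficient of $c$ on the right-hand side is $\leq 0$. We may therefore discard the terms involving $c$. Dividing by $M$, letting $M$ tend to infinity and then $\varepsilon$ to $0$, we find that $\sigma\leq d+\sigma(d-2)/(d-1)$. This means that $\sigma\leq d(d-1)$, which contradicts~\eqref{eq:sigma}.
\end{proof}

\section{Rational curves over valuation rings}
\label{sec:val}

We shall use the following theorem of Koll\'ar (\cite[Theorem~1.4]{Kollocal}, see also \cite{Kolfertile}).

\begin{thm}[Koll\'ar]
\label{th:kollar}
Let $X$ be a smooth projective geometrically connected variety over a large field $\kappa$, which contains a very free rational curve over an algebraic closure of $\kappa$. For every $z\in X(\kappa)$, there is a very free morphism $g:\bP^1_\kappa\to X$ with $g(0)=z$.
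\end{thm}

The next proposition is an integral version of it, for hypersurfaces. Note that the curve $\gamma$ has no linear term, and that the integer $a$ depends neither on $V$ nor on $z$.

\begin{prop}
\label{prop:teeth}
Let $R$ be a ring and $\varpi\in R$. Let $F$ be a form over $R$ with $N>d^2$ that is nonsingular over every field which is an $R[1/\varpi]$-algebra. There exists an integer $a\geq 0$ with the following property.

Let $V$ be an $R$-algebra which is a henselian valuation ring and in which $\varpi$ is neither zero nor a unit. Let $z\in V^N$ be a primitive zero of $F$. Then there exist $e\geq 2$ and
\[
\gamma\in z+\varpi t^2V[t]_{e-2}^N
\]
such that $F(\gamma)=0$ and such that for every $P\in V[t]_{de-2}$, the equation
\begin{equation}
\label{eq:nu}
\dF_\gamma(ctz+t^2Q)=\varpi^at^2P
\end{equation}
has a solution $(c,Q)\in V\oplus V[t]_{e-2}^N$.
\end{prop}

If $\gamma\equiv z\bmod t^2$, then $\dF_\gamma(z)\equiv d\cdot F(z)=0\bmod t^2$. We may thus define a linear map
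\[
\nu_\gamma:V\oplus V[t]_{e-2}^N\to V[t]_{de-2},\qquad(c,Q)\mapsto t^{-2}\,\dF_\gamma(ctz+t^2Q),
\]
and the last condition says that $\varpi^a$ kills its cokernel. We first examine $\nu_\gamma$ over a field.

\begin{lem}
\label{lem:nu}
Let $F$ be nonsingular over a field $\kappa$. Let $\gamma\in z+t^2\kappa[t]_{e-2}^N$ be a zero of $F$ whose entries have no common zero in $\bP^1$ as sections of $\sO(e)$. If the associated morphism $g:\bP^1\to X$ is very free, then $\nu_\gamma$ is onto.
\end{lem}

\begin{proof}
Let $P\in\kappa[t]_{de-2}$. By~\eqref{eq:euler}, we have $H^1(\bP^1,\sK_\gamma(-1))=0$. By~\eqref{eq:kernel}, there is therefore $v\in\kappa[t]_{e-1}^N$ with $\dF_\gamma(v)=tP$. The vector $v(0)$ lies in the kernel of $\dF_z$, which is the fibre of $\sK_\gamma$ at $0$.

The bundle $g^*T_X(-1)$ is globally generated, and its global sections lift to $\sK_\gamma(-1)$ because $H^1(\bP^1,\sO(-1))=0$. Hence there are $v'\in\kappa[t]_{e-1}^N$ and $c\in\kappa$ such that $\dF_\gamma(v')=0$ and $v'(0)=v(0)-cz$. Writing $v-v'=cz+tQ$, we get $\nu_\gamma(c,Q)=P$.
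\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:teeth}]
Assume that for every $n\geq 0$, there is a pair $(V_n,z_n)$ for which the conclusion fails with $a=n$. Let $(V,z)$ be the ultraproduct of these pairs along a nonprincipal ultrafilter. Then $V$ is a henselian valuation ring in which $\varpi$ is neither zero nor a unit, and $z$ is a primitive zero of $F$.

The ring $W=V[1/\varpi]$ is a valuation ring with maximal ideal $\kp=\bigcap_n\varpi^nV$. As $V$ is henselian, so are the valuation rings $W$ and $V/\kp$. The latter is not a field, and its fraction field is $\kappa=W/\kp$. It follows that $\kappa$ is large (see \cite{Pop}).

The form $F$ is nonsingular over $\kappa$. By Theorems~\ref{th:free} and~\ref{th:kollar}, there is a very free curve over $\kappa$ through the image $\bar z$ of $z$. Represent it by a zero $\bar\gamma_0\in\bar z+t\kappa[t]_{e_0-1}^N$ of $F$ whose entries have no common zero as sections of $\sO(e_0)$. Consider the morphism of affine spaces over $W$
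\[
W[t]_{e_0-1}^N\to W[t]_{de_0-1},\qquad v\mapsto t^{-1}F(z+tv).
\]
Its differential at the $\kappa$-point given by $\bar\gamma_0$ is $\dF_{\bar\gamma_0}$, which is onto since $\sK_{\bar\gamma_0}(-1)$ has no first cohomology. As $W$ is henselian, we can lift $\bar\gamma_0$ to a zero $\gamma_0\in z+tW[t]_{e_0-1}^N$ of $F$.

Set $e=2e_0$ and $\gamma(t)=\gamma_0(\varpi^bt^2)$, with $b$ so large that $\gamma\in z+\varpi t^2V[t]_{e-2}^N$. The reduction of $\gamma$ modulo $\kp$ defines a very free curve, as ampleness is preserved by finite pull-backs. By Lemma~\ref{lem:nu} and Nakayama's lemma, the map $\nu_\gamma$ is onto over $W$. Its cokernel over $V$ is therefore killed by some power $\varpi^a$.

For these values of $a$ and $e$, the conclusion of the proposition asserts that a finite system of polynomial equations has a solution. It holds for $(V,z)$, hence for $(V_n,z_n)$ for infinitely many $n$. Taking $n\geq a$ yields a contradiction.
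\end{proof}

\section{A uniform Hensel lemma}
\label{sec:hensel}

\begin{thm}
\label{th:hensel}
Let $(R,\km)$ be a two-dimensional complete normal noetherian local domain with fraction field $K$. Let $F$ be a form over $R$ with $N>d^2$ that is nonsingular over $K$. There exists a nonzero $\theta\in R$ such that $F$ has a nontrivial zero over $K$ as soon as there is a nonzero $s\in R^N$ with $F(s)\in\theta\cdot(s_1R+\dots+s_NR)^d$.
\end{thm}

We define $\theta$ in \S\ref{ss:constants}. Given $s$, we construct a surface, a divisor and some sheaves in \S\S\ref{ss:surface}--\ref{ss:sheaves}, and we solve the equation in \S\ref{ss:solve}.

\subsection{The choice of $\theta$}
\label{ss:constants}

By Lipman's theorem \cite{Lipman}, there is a projective birational morphism $S_0\to\Spec(R)$ with $S_0$ regular. It is an isomorphism outside the closed point. After blowing up a point, we may assume that its closed fibre is a connected curve. Choose a nonzero $\varpi\in\km$ such that:
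\begin{enumerate}[(a)]
\item $\varpi$ kills the finitely generated torsion $R$-module $H^1(S_0,\sO_{S_0})$;
\item the ideal $(F,\partial_1F,\dots,\partial_NF)\subset R[T_1,\dots,T_N]$ contains $\varpi T_1^l,\dots,\varpi T_N^l$ for some~$l$.
\end{enumerate}
Condition (b) can be met by the Nullstellensatz. It implies that $F$ satisfies the hypothesis of Proposition~\ref{prop:teeth}. Let $a$ be the integer given by this proposition, and set
\[
h=a+3,\qquad\tau=\varpi^{2h+1},\qquad\theta=\varpi\tau^2.
\]
From now on, we fix a nonzero $s\in R^N$ with $F(s)\in\theta\cdot(s_1R+\dots+s_NR)^d$.

\subsection{The surface and the polar divisor}
\label{ss:surface}

Blowing up closed points, we obtain a regular scheme $S\to S_0$ on which the ideal sheaf $\sL$ generated by $s_1,\dots,s_N$ is invertible. We view $\sL$, as well as all the sheaves of rank $1$ introduced below, as subsheaves of the constant sheaf $K$. We have
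\begin{equation}
\label{eq:approx}
F(s)\in\varpi\tau^2H^0(S,\sL^d).
\end{equation}

The module $H^1(S,\sO_S)=H^1(S_0,\sO_{S_0})$ is killed by $\varpi$, and coherent sheaves on $S$ have no second cohomology. Hence $\varpi$ kills the first cohomology group of any globally generated coherent sheaf on $S$, such as $\sL$ or $\sL^d$.

Let $\sK$ be the kernel of $\dF_s:\sL^{\oplus N}\to\sL^d$. At a closed point of $S$, the element $\varpi$ lies in the maximal ideal, and $s$ is primitive in any trivialization of $\sL$. By (b), the ideal generated by $F(s)$ and the $\partial_jF(s)$ contains $\varpi$. As $F(s)$ is divisible by $\varpi^2$, it can be omitted. Thus
\begin{equation}
\label{eq:image}
\varpi\sL^d\subset\dF_s(\sL^{\oplus N}).
\end{equation}

\begin{lem}
\label{lem:points}
Every irreducible component $E$ of the closed fibre of $S$ contains a closed point $p$, lying on no other component, with the following property. Let $A=\widehat{\sO}_{S,p}$. For a suitable trivialization of $\sL$ at $p$, there exist $e\geq 2$, $z\in s+\tau^2A^N$ and $\gamma\in z+\varpi t^2A[t]_{e-2}^N$ such that $F(\gamma)=0$ and such that \eqref{eq:nu} has a solution in $A\oplus A[t]_{e-2}^N$ for every $P\in A[t]_{de-2}$.
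\end{lem}

\begin{proof}
Let $\eta$ be the generic point of $E$ and $V$ be the henselization of the discrete valuation ring $\sO_{S,\eta}$. Trivialize $\sL$ near $\eta$. By \eqref{eq:image}, some $\partial_jF(s)$ divides $\varpi$ in $V$. By \eqref{eq:approx} and Hensel's lemma, $F$ has a zero $z\in s+\tau^2V^N$. Proposition~\ref{prop:teeth} now gives the required data over $V$.

It suffices to solve \eqref{eq:nu} when $P$ is a monomial, so that only finitely many elements of $V$ and finitely many identities are involved. They come from an \'etale $S$-scheme $S'$ with a point $\eta'$ above $\eta$ that has the same residue field as $\eta$. The closure of $\eta'$ maps birationally to $E$. For all but finitely many closed points $p\in E$, the morphism $\Spec(\widehat{\sO}_{S,p})\to S$ therefore lifts to $S'$, and we pull back the data along such a lift.
\end{proof}

Let $\Sigma$ be a set consisting of one such point on each component. For $p\in\Sigma$, choose a prime ideal of height $1$ of $\sO_{S,p}$ that does not contain $\km$, and let $D_p\subset S$ be the corresponding prime divisor. It is proper and quasi-finite, hence finite, over $R$. Being integral, it is the spectrum of a complete local ring. In particular, $p$ is its only closed point and the $D_p$ are pairwise disjoint.

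The divisor $\sum_pD_p$ has positive degree on every component of the closed fibre, and so it is ample. By Serre's vanishing theorem, it has a positive multiple $D$ such that
\begin{equation}
\label{eq:serre}
H^1(S,\sK(D))=0.
\end{equation}

If $\sF$ is a coherent sheaf and $p\in\Sigma$, we write $\sF_p$ for the \emph{completed} stalk of $\sF$ at $p$. An element of $K$ is a global section of a coherent subsheaf $\sF\subset K$ if and only if it is a section over $S\setminus D$ and belongs to $\sF_p$ for all $p\in\Sigma$.

\begin{lem}
\label{lem:global}
Let $\sF'\subset\sF$ be coherent sheaves on $S$ that coincide outside $D$, with $\sF'$ globally generated.
\begin{enumerate}[(i)]
\item The module $H^1(S,\sF)$ is killed by $\varpi$.
\item Given $v_p\in\varpi\sF_p$ for $p\in\Sigma$, there is $v\in H^0(S,\sF)$ with $v-v_p\in\sF'_p$ for all~$p$.
\end{enumerate}
\end{lem}

\begin{proof}
The sheaf $\sF/\sF'$ is supported on $D$, which is finite over the complete ring $R$. Hence $H^1(S,\sF/\sF')=0$ and $H^0(S,\sF/\sF')=\bigoplus_p\sF_p/\sF'_p$. Both assertions follow from the long exact sequence of cohomology, as $\varpi$ kills $H^1(S,\sF')$.
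\end{proof}

\subsection{Sheaves of functions with poles}
\label{ss:sheaves}

Let $\Lambda=\tau\sO_S(D)\subset K$. For $j\in\{1,2\}$, define
\[
\sE_j=(\Lambda^j+\dots+\Lambda^{e})\,\sL,\qquad\sW_j=(\Lambda^j+\dots+\Lambda^{de})\,\sL^d,
\]
where, near $D_p$, the integer $e$ is the one attached to $p$ by Lemma~\ref{lem:points}. This makes sense because, for any $e\geq 2$,
\begin{equation}
\label{eq:outside}
\sE_j=\tau^j\sL\quad\text{and}\quad\sW_j=\tau^j\sL^d\quad\text{on }S\setminus D.
\end{equation}
We set $M=H^0(S,\sE_1)^{\oplus N}$ and $W_j=H^0(S,\sW_j)$. These are finitely generated $R$-submodules of $K^N$ and of $K$.

When working at a point $p\in\Sigma$, we use the trivialization of $\sL$ and the notation $A$, $e$, $z$, $\gamma$ of Lemma~\ref{lem:points}. We choose a local equation $f$ of $D$, and we set
\[
\lambda=\tau/f\in\Frac(A),\qquad A_l=A+A\lambda+\dots+A\lambda^l.
\]
Then $\tau\in\lambda A$, the vector $\gamma(\lambda)\in A_e^N$ is a zero of $F$, and
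\[
\sE_{j,p}=\lambda^jA_{e-j},\qquad\sW_{j,p}=\lambda^jA_{de-j}.
\]

\subsection{Solving the equation}
\label{ss:solve}

The proof of Theorem~\ref{th:hensel} has four steps. In the first one, we insert the curves $\gamma$ along $D$. The next two show that the linearized equation can then be solved with a loss of $\varpi^h$ only. The last one is Newton's method.

\begin{Step}
\label{step1}
There exists $u\in s+H^0(S,\sE_2)^{\oplus N}$ such that $u-\gamma(\lambda)\in\tau^2A^N$ at every $p\in\Sigma$. It satisfies $F(u)\in\tau W_1$.
\end{Step}

\begin{proof}
The entries of $\gamma(\lambda)-z$ lie in $\varpi\sE_{2,p}$, and $z-s\in\tau^2A^N$. The existence of $u$ thus follows from Lemma~\ref{lem:global}~(ii), applied to $\tau^2\sL\subset\sE_2$.

Outside $D$, we have $F(u)\equiv F(s)\equiv 0$ modulo $\tau^2\sL^d=\tau\sW_1$, by \eqref{eq:approx} and \eqref{eq:outside}. At $p\in\Sigma$, expanding $F$ around its zero $\gamma(\lambda)$ gives $F(u)\in\tau^2A_{(d-1)e}\subset\tau\lambda A_{de-1}$.
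\end{proof}

We fix such a $u$. At $p\in\Sigma$, its entries lie in $A_e$, so that $\dF_u$ maps $\sE_1^{\oplus N}$ to $\sW_1$. For every $j$, we have
\begin{equation}
\label{eq:derivs}
\partial_jF(u)-\partial_jF(s)\in\lambda^2A_{(d-1)e-2},\qquad\partial_jF(u)-\partial_jF(\gamma(\lambda))\in\tau^2A_{(d-1)e}.
\end{equation}
Outside $D$, we have $\partial_jF(u)-\partial_jF(s)\in\tau^2\sL^{d-1}$.

\begin{Step}
\label{step2}
One has $\varpi^2W_1\subset\dF_u(M)+W_2$.
\end{Step}

\begin{proof}
Let $w\in W_1$. The kernel of the surjection $\Lambda\sL^d\oplus\sW_2\to\sW_1$ is isomorphic to $\Lambda\sL^d\cap\sW_2$. This sheaf contains $\tau^2\sL^d$ and coincides with it outside $D$. By Lemma~\ref{lem:global}~(i), we can write
\[
\varpi w=\tau w_1+w_2,\qquad w_1\in H^0(S,\sL^d(D)),\quad w_2\in W_2.
\]
By \eqref{eq:image} and \eqref{eq:serre}, there is $v\in H^0(S,\sL(D))^{\oplus N}$ with $\dF_s(v)=\varpi w_1$. Then $\tau v\in M$. The difference $\dF_u(\tau v)-\dF_s(\tau v)$ lies in $\tau^3\sL^d$ outside $D$, and in $\lambda^3A_{(d-1)e-2}\subset\sW_{2,p}$ at $p\in\Sigma$, by~\eqref{eq:derivs}. Hence $\varpi^2w-\dF_u(\tau v)\in W_2$.
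\end{proof}

\begin{Step}
\label{step3}
One has $\varpi^{a+1}W_2\subset\dF_u(M)+\tau W_1$.
\end{Step}

\begin{proof}
Let $w\in W_2$. At $p\in\Sigma$, write $w=\lambda^2P(\lambda)$ with $P\in A[t]_{de-2}$. Solving \eqref{eq:nu}, multiplying by $\varpi$ and evaluating at $t=\lambda$, we find $c\in\varpi A$ and $q\in\varpi\sE_{2,p}^{\oplus N}$ with
\[
\dF_{\gamma(\lambda)}(c\lambda z+q)=\varpi^{a+1}w.
\]
Apply Lemma~\ref{lem:global}~(ii) to $\tau\sO_S\subset\Lambda$ and to $\tau^2\sL\subset\sE_2$. We obtain $g\in H^0(S,\Lambda)$ and $v\in H^0(S,\sE_2)^{\oplus N}$ such that $g-c\lambda\in\tau A$ and $v-q\in\tau^2A^N$ at every $p\in\Sigma$. The vector $gs+v$ belongs to $M$. We claim that
\[
\dF_u(gs+v)-\varpi^{a+1}w\in\tau W_1.
\]

Note first that $\dF_u(s)\in W_1$, in view of the identity $\dF_s(s)=d\cdot F(s)$, of \eqref{eq:approx}, and of the above estimates for $\partial_jF(u)-\partial_jF(s)$. Outside $D$, the three terms $g\,\dF_u(s)$, $\dF_u(v)$ and $w$ therefore lie in $\tau^2\sL^d=\tau\sW_1$.

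At $p\in\Sigma$, we have
\[
(gs+v)-(c\lambda z+q)=(g-c\lambda)s+c\lambda(s-z)+(v-q)\in\tau As+\tau\sE_{1,p}^{\oplus N},
\]
and $\dF_u$ maps this module into $\tau\sW_{1,p}$. Moreover, by~\eqref{eq:derivs}, the images of $c\lambda z+q$ by $\dF_u$ and by $\dF_{\gamma(\lambda)}$ differ by an element of $\tau^2\sW_{1,p}$. The claim follows.
\end{proof}

\begin{Step}
There exists $\delta\in M$ with $F(u+\delta)=0$ and $u+\delta\neq 0$.
\end{Step}

\begin{proof}
Steps~\ref{step2} and~\ref{step3} give $\varpi^hW_1\subset\dF_u(M)+\tau W_1$. As $\tau\in\varpi^h\km$, Nakayama's lemma, applied to $\varpi^h(W_1/\dF_u(M))$, shows that
\begin{equation}
\label{eq:onto}
\varpi^hW_1\subset\dF_u(M).
\end{equation}

We construct elements $\delta_n\in\varpi^{h+1}M$, for $n\geq 1$, such that $F(u+\delta_n)\in\varpi^{2h+n}W_1$. By Step~\ref{step1}, we can take $\delta_1=0$. Given $\delta_n$, use \eqref{eq:onto} to choose $\epsilon\in\varpi^{h+n}M$ with $\dF_u(\epsilon)=-F(u+\delta_n)$, and set $\delta_{n+1}=\delta_n+\epsilon$. Then
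\[
F(u+\delta_{n+1})=F(u+\delta_n+\epsilon)-F(u+\delta_n)-\dF_u(\epsilon)
\]
is an $R$-linear combination of products of $d$ entries of $u$, $\delta_n$ and $\epsilon$. Each product has a factor that is an entry of $\epsilon$, and a second factor that is an entry of $\delta_n$ or of $\epsilon$. Since $\sE_1(\sL+\sE_1)^{d-1}\subset\sW_1$, it lies in $\varpi^{2h+n+1}W_1$, as required.

As $R$ is complete, the sequence $\delta_n$ converges to some $\delta\in M$, and $F(u+\delta)$ belongs to $\bigcap_n\varpi^nW_1=0$. At a generic point of the closed fibre of $S$, the vector $u+\delta$ is congruent to the primitive vector $s$ modulo $\tau$, by~\eqref{eq:outside}. It is therefore nonzero. This completes the proof of Theorem~\ref{th:hensel}.
\end{proof}

\section{Forms over two-dimensional fields}
\label{sec:fields}

\subsection{Approximating the coefficients}

\begin{lem}
\label{lem:dense}
Let $R$ be a two-dimensional complete normal noetherian local domain that contains a field and whose residue field $k$ is $C_i$. There exists a subring $R'\subset R$ with the same fraction field as $R$ that has the following property. For every nonzero $\theta\in R$, there is a subring $\widetilde R\subset R$ whose fraction field is $C_{i+2}$, such that $R'\subset\widetilde R+\theta R$.
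\end{lem}

\begin{proof}
By the Cohen structure theorem, in the form given to it by Gabber in positive characteristic \cite[Expos\'e~IV, Th\'eor\`eme~2.1.1]{ILO}, the ring $R$ is finite and generically \'etale over a subring $R_0=k[[x,y]]$. Choose $\xi\in R$ that generates $\Frac(R)$ over $\Frac(R_0)$. Its minimal polynomial $G\in R_0[T]$ satisfies $G'(\xi)\neq 0$. We set $R'=R_0[\xi]$.

Given $\theta$, choose a nonzero element $\rho$ of the maximal ideal of $R_0$ that is divisible in $R$ by $\theta\,G'(\xi)$. Only finitely many of the prime elements $x-y^n$ of $R_0$ divide $\rho$. After replacing $x$ with one of the others, we may assume that $x$ does not divide $\rho$. The Weierstrass division theorem then gives
\[
R_0=k[[x]][y]+\rho^3R_0.
\]

Let $\widetilde G$ be a monic polynomial with coefficients in $k[[x]][y]$ that is congruent to $G$ modulo $\rho^3$. Then $\widetilde G(\xi)\in\rho^3R$, while $\widetilde G'(\xi)$ is the product of $G'(\xi)$ and of a unit, hence divides $\rho$. By Newton's lemma, $\widetilde G$ has a root $\tilde\xi\in\xi+\rho R$. The ring $\widetilde R=k[[x]][y][\tilde\xi]$ satisfies $R'\subset\widetilde R+\rho R\subset\widetilde R+\theta R$. Its fraction field is a finite extension of $k((x))(y)$. It is $C_{i+2}$ by the theorems of Greenberg \cite{Greenberg} and of Tsen--Lang--Nagata \cite{Lang,Nagata}.
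\end{proof}

\subsection{The main theorem}

\begin{thm}
\label{th:main}
Let $R$ be a two-dimensional excellent henselian local domain that contains a field and whose residue field is $C_i$. Let $F$ be a nonsingular form over $K=\Frac(R)$. If $N>d^{i+2}$, then $F$ has a nontrivial zero over $K$.
\end{thm}

\begin{proof}
By Popescu's theorem \cite{Popescu}, the solutions in the completion $\widehat R$ of a system of polynomial equations over $R$ can be approximated by solutions in $R$. It follows that $\widehat R$ is a domain and that it suffices to find a nontrivial zero of $F$ over its fraction field. We may thus assume that $R$ is complete. We may then replace $R$ with its normalization, since a finite extension of a $C_i$ field is $C_i$.

Let $R'\subset R$ be given by Lemma~\ref{lem:dense}. After scaling $F$, we may assume that its coefficients lie in $R'$. As $N>d^2$, Theorem~\ref{th:hensel} applies to $F$ and provides a nonzero $\theta\in R$. Let $\widetilde R$ be the corresponding ring in Lemma~\ref{lem:dense}, and choose a form $\widetilde F$ of degree $d$ over $\widetilde R$ that is congruent to $F$ modulo $\theta R$.

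Since $\Frac(\widetilde R)$ is $C_{i+2}$, the form $\widetilde F$ has a nontrivial zero $s\in\widetilde R^N\subset R^N$. Then
\[
F(s)=(F-\widetilde F)(s)\in\theta\cdot(s_1R+\dots+s_NR)^d,
\]
and we conclude by Theorem~\ref{th:hensel}.
\end{proof}

\begin{cor}
\label{cor:birch}
Let $K$ be as in Theorem~\ref{th:main} and let $F$ be any form of degree $d$ over $K$. If the locus $F=\partial_1F=\dots=\partial_NF=0$ has codimension $>d^{i+2}$ in $\bA^N_K$, then $F$ has a nontrivial zero over $K$.
\end{cor}

\begin{proof}
As $K$ is infinite, Bertini's theorem shows that the restriction of $F$ to a general subspace of $K^N$ of dimension $d^{i+2}+1$ is nonsingular.
\end{proof}

\begin{rmks}
\label{rmks:final}
(i) The bound in Theorem~\ref{th:main} cannot be improved. Let $\phi$ be a form of degree $d$ in $d^i$ variables over $k$ with no nontrivial zero: for instance $T^d$ if $i=0$, or a norm form if $k$ is finite and $i=1$. Take $d^2$ disjoint sets of variables $T^{(j,l)}$, and set
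\[
\Phi=\sum_{0\leq j,l<d}x^jy^l\,\phi(T^{(j,l)}).
\]
On primitive vectors over $k((x))[[y]]$, the values of $\Phi$ have $y$-adic valuation $<d$. Let $\Psi$ be a form of degree $d$ in the same $d^{i+2}$ variables over $k[[x,y]]$ that is nonsingular over $k((x,y))$. For $n\geq d$, the form $\Phi+y^n\Psi$ has no nontrivial zero over $k((x,y))$. It is nonsingular for all but finitely many $n$.

(ii) Nonsingularity enters through condition (b) of \S\ref{ss:constants}, on which both \eqref{eq:image} and our use of Proposition~\ref{prop:teeth} depend. A singular form is a limit of nonsingular ones, but the element $\theta$, and with it the order of vanishing of the zeros that we construct, is not controlled along such a limit. This is why we do not obtain the full $C_{i+2}$ property.
\end{rmks}

\end{document}
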